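\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Entanglement entropy of random spin chains from anti-symmetric tridiagonal matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground states of the random XX chain and of the critical random transverse field Ising chain are determined by an anti-symmetric tridiagonal matrix with independent entries. Refael and Moore predicted that the mean entanglement entropy of $L$ consecutive spins grows as $\frac13\log 2\,\log L$ in the first model, and half as fast in the second. We prove this, with a bounded error, when the logarithms of the couplings have a moment of order greater than two. We also prove that the entropy has Gaussian fluctuations with an explicit variance, and that the mean spin correlation obeys a summed form of Fisher's inverse square law, with the predicted universal amplitude. The proofs express the entanglement across a bond through the first components of the eigenvectors on its two sides. These data obey a random recurrence, which reduces the problem to counting the zeros of a piecewise linear process.
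\end{abstract}
\maketitle

\section{Introduction}

A quantum spin chain at a critical point can be recognized from the entanglement in its ground state. The entropy of a block of $L$ spins grows as $\frac c3\log L$, where $c$ is the central charge \cite{VLRK}. For the homogeneous XX chain, $c=1$, and the result follows from Toeplitz asymptotics \cite{JK}. Disorder in the couplings destroys both the Toeplitz structure and the conformal symmetry. The standard examples are the random XX chain and the random transverse field Ising chain,
\[
\mathcal H_{\rm XX}=\sum_j b_j(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}),\qquad
\mathcal H_{\rm Is}=-\sum_j (b_{2j-1}\sigma^z_j+b_{2j}\sigma^x_j\sigma^x_{j+1}).
\]
We work under the following hypothesis.

\medskip\noindent
{\bf (A)} {\it The $b_j>0$, $j\in\mathbb Z$, are independent and not all deterministic, and their law depends only on the parity of $j$. Furthermore $\E|\log b_j|^p<\infty$ for some $p>2$, and $\E\log b_0=\E\log b_1$.}
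\medskip

The last equality places the chain at its critical point. According to the strong disorder renormalization group of Dasgupta and Ma \cite{DM} and Fisher \cite{Fi94,Fi95}, the ground state of $\mathcal H_{\rm XX}$ then resembles a product of singlets, formed on all length scales. By counting the singlets which leave a block, Refael and Moore \cite{RM} predicted that the mean entropy still grows logarithmically, with $c$ replaced by $\log 2$ for the XX chain and by $\frac12\log 2$ for the Ising chain. This has been confirmed numerically \cite{La}. The same heuristic has been used to predict the distribution of the entropy \cite{FCM,DMH} and the amplitude of the spin correlation \cite{HVLM}.

Rigorous results on entanglement in disordered chains mostly concern the localized regime, where the entropy is bounded \cite{AS,EPS}. The closest result that we know of is a logarithmic lower bound, without a sharp constant, for the random dimer model \cite{MPS}. For the critical chains above, the density of states near zero is understood \cite{Dy,KV}, and the small eigenvalues of the related Sinai walk are described in \cite{BF}. Fisher's picture has also been justified for the classical random field Ising chain \cite{CGH}. We know of no earlier proof of the Refael--Moore law.

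Our aim is to prove this law by random matrix methods. The Jordan--Wigner transformation reduces both chains to the matrix
\begin{equation}\label{A}
A=\begin{bmatrix}\ddots&\ddots&&&\\ \ddots&0&b_0&&\\ &-b_0&0&b_1&\\ &&-b_1&0&\ddots\\ &&&\ddots&\ddots\end{bmatrix}.
\end{equation}
A diagonal unitary matrix conjugates $iA$ to the symmetric matrix $H$ with $H_{j,j+1}=b_j$ and zero diagonal. Almost surely $\sum 1/b_j$ diverges in both directions, so $H$ is essentially self-adjoint. Almost surely zero is not an eigenvalue, because on each sublattice the modulus of a solution of $H\psi=0$ is the exponential of a centred random walk. Hence
\[
\Sigma={\rm sgn}\,H
\]
is a unitary involution, and is the strong limit of its finite volume versions. It determines the ground state, by which we mean the limit of the ground states of finite open chains (with an even number of sites in the XX case).

Let $I=\{1,\dots,L\}$, and let $s_1,\dots,s_L\in[0,1]$ be the singular values of $\one_I\Sigma\one_{I^c}$. The R\'enyi entropy of index $\alpha$ of the block $I$ in the XX chain is
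\begin{equation}\label{S}
\mathcal S_\alpha(L)=\sum_{i=1}^L g_\alpha(s_i),\qquad
g_\alpha(s)=\frac{\log(\nu_+^\alpha+\nu_-^\alpha)}{1-\alpha},\qquad \nu_\pm=\frac{1\pm\sqrt{1-s^2}}2 .
\end{equation}
The limit $\alpha\to1$ gives the von Neumann entropy $\mathcal S_1$. The entropy of $L$ consecutive spins in the Ising chain is $\frac12\mathcal S_\alpha(2L)$. For these standard facts see \cite{VLRK,IJ}. A singlet leaving the block corresponds to $s_i=1$, and $g_\alpha(1)=\log 2$.

We can now state our results.

\begin{thm}\label{one}
Assume {\rm (A)} and let $\frac12\le\alpha<\infty$. As $L\to\infty$,
\[
\E\,\mathcal S_\alpha(L)=\frac{\log 2}{3}\log L+O(1).
\]
For the Ising chain the coefficient is $\frac16\log2$. Moreover $\E\sum_i s_i(1-s_i)=O(1)$ and $\E|\mathcal S_\alpha(L)-\mathcal S_1(L)|=O(1)$.
\end{thm}

The last assertions say that the ground state is entangled as a collection of singlets would be, up to an error of bounded mean. The fluctuations are universal too.

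\begin{thm}\label{two}
Under the same assumptions,
\[
\frac{\mathcal S_\alpha(L)-\frac13\log2\,\log L}{\log 2\,\sqrt{\frac7{27}\log L}}
\]
converges in distribution to a standard normal variable.
\end{thm}

Our third result concerns the mean correlation $G(r)=-\E\langle\sigma^z_0\sigma^z_r\rangle$ of the XX chain. Wick's theorem gives $G(r)=\E\,\Sigma_{0r}^2$ for $r\ge1$, which vanishes for even $r$. Fisher \cite{Fi94} predicted decay as $r^{-2}$, and in our normalization the amplitude predicted in \cite{HVLM} is $G(r)\sim 1/(3r^2)$ for odd $r$.

\begin{thm}\label{three}
Assume {\rm (A)}, with the $b_j$ identically distributed. Then $\sum_{r>L}G(r)\sim 1/(6L)$ as $L\to\infty$.
\end{thm}

We do not prove the pointwise form of this last prediction. Nor do we treat $\alpha<\frac12$, or the interacting Heisenberg chain, which is also considered in \cite{RM}.

The method has a parallel in the work of Dumitriu and Forrester \cite{DF} on finite matrices of the form (\ref{A}), which arise, with $\chi$-distributed entries, from the Householder reduction of anti-symmetric Gaussian matrices. They describe such a matrix in two ways: by its independent entries, and by its eigenvalues $\pm i\lambda_j$ together with the first components $q_j$ of its eigenvectors. The link is a ratio of consecutive characteristic polynomials. In terms of $(\lambda_j,q_j)$ this ratio is a sum of simple fractions, while in terms of the entries it obeys a random recurrence. We apply this correspondence on each side of a bond, at imaginary values of the spectral parameter. The first description shows that the entanglement across the bond depends on each half of the chain only through this one function. The second description gives the asymptotics of the function. Its interpretation as a random walk between two walls is an old one \cite{ER}, and the recurrence itself goes back to Dyson \cite{Dy}.

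In Section \ref{s2} we obtain an exact formula for the off-diagonal block of $\Sigma$. Section \ref{s3} contains two estimates for the recurrence, and in Section \ref{s4} its solution is approximated by a Brownian functional. Theorems \ref{one} and \ref{two} are proved in Section \ref{s5}, and Theorem \ref{three} in Section \ref{s6}. An explicit calculation with Brownian motion is left to the Appendix.

\section{Cutting the matrix at one bond}\label{s2}

Multiplying all the $b_j$ by a constant leaves $\Sigma$ unchanged, so we may suppose that $\xi_j:=2\log b_j$ has mean zero. Put $2\sigma^2=\E\xi_1^2+\E\xi_2^2>0$. Throughout, $\eta=e^{-t}$ with $t\in\mathbb R$, and a prime denotes $d/dt$. Constants $C$ depend only on $p$, $\alpha$ and the laws of $b_0,b_1$.

Let $H_k$ be the restriction of $H$ to the sites $k,k+1,\dots$, and let $\mu_k$ be its spectral measure at the vector $\delta_k$. For a finite matrix this measure has masses $q_j^2$ at $\pm\lambda_j$. As $\mu_k$ is symmetric, $\langle\delta_k,(H_k-i\eta)^{-1}\delta_k\rangle=if_k$, where
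\begin{equation}\label{rec}
f_k=\int\frac{\eta\,d\mu_k(\lambda)}{\lambda^2+\eta^2},\qquad f_k=\frac1{\eta+b_k^2f_{k+1}} .
\end{equation}
The second equation is the Schur complement formula. In particular $0<f_k\le1/\eta$. Define $\varphi(t)=\log f_1$, and define real vectors $x(t),y(t)$ by
\[
\psi:=(H_1-i\eta)^{-1}\delta_1=\sqrt{f_1/\eta}\;(x+iy).
\]
Since $\|\psi\|^2=f_1/\eta$, we have $\|x\|^2+\|y\|^2=1$. For a set $J$ of positive sites write
\[
\pi_J(t)=\|\one_Jx\|^2+\|\one_Jy\|^2,\qquad \Pi_n=\pi_{\{n+1,n+2,\dots\}} .
\]

\begin{lemma}\label{xy}
The vector $y$ is supported on the odd sites and $x$ on the even sites. The sign of each component is independent of $t$. Furthermore
\begin{equation}\label{norms}
\|y\|^2=\frac{1+\varphi'}2,\qquad \|x\|^2=\frac{1-\varphi'}2,\qquad \|y'\|\le2\|x\|,\qquad \|x'\|\le2\|y\|,
\end{equation}
and $\Pi_n=\prod_{k=1}^n(1-\eta f_k)$.
\end{lemma}

\begin{proof}
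On the sites beyond $n$ we have $\psi=-b_n\psi(n)(H_{n+1}-i\eta)^{-1}\delta_{n+1}$. Thus $\psi(1)=if_1$ and $\psi(n+1)=-ib_nf_{n+1}\psi(n)$, which proves the statements on supports and signs. Taking norms in the same identity gives $\Pi_n=\prod_{k\le n}b_k^2f_kf_{k+1}$, and $b_k^2f_kf_{k+1}=1-\eta f_k$ by (\ref{rec}).

In $L^2(\mu_1)$ we have $y=\eta^{3/2}f_1^{-1/2}/(\lambda^2+\eta^2)$ and $x=\lambda y/\eta$. Differentiating the integral in (\ref{rec}) gives $\varphi'=\|y\|^2-\|x\|^2$. Differentiating $y$ and $x$ then gives
\[
y'=\|x\|^2y-\frac{2\lambda\eta}{\lambda^2+\eta^2}\,x,\qquad
x'=-\|y\|^2x+\frac{2\lambda\eta}{\lambda^2+\eta^2}\,y ,
\]
and (\ref{norms}) follows.
\end{proof}

We attach the subscript $+$ to these objects when they are to be distinguished from their mirror images. The latter are built from the sites $0,-1,\dots$ and the couplings $b_{-1},b_{-2},\dots$, and carry the subscript $-$. Everything proved for one side holds for the other. Put
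\[
\Phi(t)=\varphi_+(t)+\varphi_-(t)+\xi_0,\qquad w(u)=\frac1{2\pi\cosh(u/2)} .
\]
Note that $w$ is a probability density, $w(u)\le e^{-|u|/2}/\pi$ and $|(\log w)'|\le\frac12$.

\begin{prop}\label{cut}
For $m\le0<n$,
\begin{equation}\label{Sig}
\Sigma_{mn}=\int_{\mathbb R}2w(\Phi(t))\,\big(y_-(m)y_+(n)-x_-(m)x_+(n)\big)\,dt .
\end{equation}
\end{prop}

\begin{proof}
Let $u=(H-i\eta)^{-1}\delta_n$, and write $f_\pm=e^{\varphi_\pm}$. On the left half $u=-b_0u(1)\psi_-$. On the right half we find $u(1)=\psi_+(n)-ib_0f_+u(0)$. Solving these equations,
\[
u(m)=-\frac{b_0\,\psi_-(m)\psi_+(n)}{1+b_0^2f_-f_+},\qquad
\eta\,{\rm Re}\,u(m)=\frac{y_-(m)y_+(n)-x_-(m)x_+(n)}{2\cosh(\Phi/2)} .
\]
Now use ${\rm sgn}\,\lambda=\frac2\pi\int_0^\infty\lambda(\lambda^2+\eta^2)^{-1}d\eta$ and the spectral theorem.
\end{proof}

This formula explains where singlets come from. Suppose that $\varphi_+$ and $\varphi_-$ both have slope close to $1$ while $\Phi$ passes through zero. By (\ref{norms}), $y_\pm$ are then almost constant unit vectors. The contribution to (\ref{Sig}) is almost of rank one, with singular value $\int 2w(2t)\,dt=1$. Slopes close to $-1$ have the same effect, with $x$ in place of $y$. Our task is to show that almost all of the integral arises in this way.

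\section{The random recurrence}\label{s3}

In this section $t\ge1$. Set
\[
Y_k=\log f_k,\qquad D_k=-\log(1-\eta f_k)\ge0,\qquad V_n=\sum_{j=1}^n(-1)^j\xi_j .
\]
The law of $Y_k$ depends only on the parity of $k$. From (\ref{rec}),
\begin{equation}\label{Y}
-Y_k=Y_{k+1}+\xi_k+D_k,\qquad -t-\log(1+b_k^2)\le Y_k\le t .
\end{equation}

\begin{lemma}\label{anti}
For every interval $U$ we have $\PP(Y_k\in U)\le C(1+|U|)/t$.
\end{lemma}

\begin{proof}
Let $W_k=Y_{k+1}+\xi_k$ and $z=W_k+t$. Then $D_k=\log(1+e^{-z})$ and $W_k+D_k=-t+\log(1+e^z)$. Since $\log(1+e^{-z})\log(1+e^z)\le1$,
\[
Y_k^2-W_k^2\le 2D_k(W_k+D_k)\le 2-2tD_k .
\]
By independence, $\E W_k^2=\E Y_{k+1}^2+\E\xi_k^2$. Summing over $k=1,2$ gives $\E(D_1+D_2)\le(\sigma^2+2)/t$.

Next, $Y_1=Y_3+\zeta+D_2-D_1$, where $\zeta=\xi_2-\xi_1$ is centred, non-degenerate and independent of $Y_3$. The function $h(u)=\E|u+\zeta|-|u|$ is continuous and non-negative, and $h(0)>0$. As $Y_1$ and $Y_3$ have the same law, for any $v\in\mathbb R$
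\[
\E\,h(Y_3-v)=\E|Y_3+\zeta-v|-\E|Y_1-v|\le\E(D_1+D_2)\le C/t .
\]
This is the claim for intervals of some fixed positive length, and hence for all intervals. Even $k$ is treated in the same way.
\end{proof}

It is useful to absorb the random walk into the unknown. Define $R_k$ by
\begin{equation}\label{R}
\log R_k=(-1)^{k-1}Y_k+V_{k-1},\qquad\text{so that}\qquad \log R_k=\log R_{k+1}+(-1)^kD_k .
\end{equation}
The recurrence (\ref{rec}) now reads $R_k=R_{k+1}+\eta e^{V_{k-1}}$ for even $k$, and $R_k^{-1}=R_{k+1}^{-1}+\eta e^{-V_{k-1}}$ for odd $k$. Hence for either choice of sign,
\begin{equation}\label{ladder}
R_k^{\pm1}\le R_n^{\pm1}+\eta\sum_{j=k}^{n-1}e^{\pm V_{j-1}}\qquad(k\le n).
\end{equation}
The next result shows that $x$ and $y$ live at distance of order $t^2$ from the cut.

\begin{lemma}\label{loc}
For $n\ge1$,
\[
\E\,\Pi_n^{1/2}\le C\Big(\frac t{\sqrt n}+\frac1{t^2}\Big),\qquad\text{and}\qquad
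\E(1-\Pi_n)^{1/2}\le C\Big(\frac n{t^2}\Big)^{1/3}\quad\text{if } t\ge\sqrt n .
\]
\end{lemma}

\begin{proof}
By (\ref{R}), $-\log\Pi_n=\sum_{k\le n}D_k\ge|V_n|-|Y_1|-|Y_{n+1}|$. The concentration inequality for sums of independent variables \cite{Pe} gives $\PP(|V_n|\le5t)\le Ct/\sqrt n$. By (\ref{Y}), $\PP(|Y_k|>2t)\le C/t^2$. Outside these events $\Pi_n\le e^{-t}$, which proves the first bound.

For the second let $M=\max_{j\le n}|V_j|$. By (\ref{ladder}), $f_k\le e^{2M}(e^{|Y_{n+1}|}+n\eta)$ for $k\le n$. Since $n\le t^2$ and $n\eta\le1$,
\[
1-\Pi_n\le\sum_{k\le n}\eta f_k\le2t^2\exp(2M+|Y_{n+1}|-t).
\]
Let $v=(nt)^{1/3}\ge t^{1/3}$. Kolmogorov's inequality gives $\PP(M>v)\le Cn/v^2$. Lemma \ref{anti} and (\ref{Y}) give $\PP(|Y_{n+1}|>t-3v)\le C(v/t+v^{-2})$. Both bounds are at most $C(n/t^2)^{1/3}$. Outside these events $1-\Pi_n\le 2t^2e^{-v}\le Ct^{-4/3}$.
\end{proof}

\section{A Brownian approximation}\label{s4}

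Let $B$ be a Brownian motion started from $0$, with variance $\sigma^2$ per unit time. For $t>0$ let $\theta(t)$ be the first time at which the range of $B$ has length $2t$, and let $c(t)$ be the midpoint of that range. Put $a(t)=1$ if $B$ is at its maximum at time $\theta(t)$, and $a(t)=-1$ if it is at its minimum. The following properties are classical (for the range of Brownian motion see \cite{Im}).

\begin{lemma}\label{zig}
The function $c$ is continuous and piecewise linear, with slope $a$. Its kinks form a Poisson process of intensity $dt/t$, and those after $t$ are independent of $B$ up to time $\theta(t)$. The variable $c(t)$ is uniform on $[-t,t]$.
\end{lemma}

\begin{proof}
While the range grows only at its upper end, $c$ has slope $1$. If $a(t)=1$, this continues up to $\tilde t>t$ exactly when $B$ rises by $2(\tilde t-t)$ before it falls by $2t$. That event has probability $t/\tilde t$. The case $a(t)=-1$ is symmetric, and the strong Markov property gives the first two claims. For $|u|<t$, the event $c(t)\ge u$ means that $B$ reaches $u+t$ before $u-t$, which has probability $(t-u)/2t$.
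\end{proof}

For two independent copies $c_\pm$, with slopes $a_\pm$, put
\[
Z=c_++c_-,\qquad \bar a=\tfrac12(a_++a_-)\in\{-1,0,1\} .
\]
Almost surely $Z\ne0$ at every kink of $c_+$ or $c_-$, so each zero of $Z$ is a change of sign with slope $2\bar a=\pm2$. Let $N(T)$ be the number of zeros in $[1,T]$. The next proposition is proved in the Appendix.

\begin{prop}\label{zeros}
The logarithms of the zeros of $Z$ form a stationary renewal process, whose spacings have Laplace transform $1/(1+3z+z^2)$. We have $\E N(T)=\frac13\log T$, and $(N(T)-\frac13\log T)/\sqrt{\frac7{27}\log T}$ is asymptotically standard normal.
\end{prop}

This spacing law is the one which Refael and Moore found for the scales at which successive singlets form across a bond.

To relate $c$ to $\varphi$ we use Sakhanenko's theorem \cite{Sa}. It states that independent centred variables $\zeta_1,\dots,\zeta_n$ can be coupled with independent centred Gaussians $\gamma_j$ of the same variances, so that
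\[
\E\max_{k\le n}\Big|\sum_{j\le k}(\zeta_j-\gamma_j)\Big|^p\le C_p\sum_{j\le n}\E|\zeta_j|^p\qquad(p>2).
\]
Apply this to the variables $\xi_{2j}-\xi_{2j-1}$, separately on each of the blocks of sites $(0,2],(2,4],(4,8],\dots$, and interpolate by Brownian bridges. We obtain a Brownian motion $B$ whose restriction to $[0,2^m]$, $m\ge1$, depends only on $b_1,\dots,b_{2^m}$ and independent auxiliary randomness. It satisfies
\begin{equation}\label{KMT}
\E\Delta_n^p\le Cn,\qquad \Delta_n:=\max\{|V_j-B_u|:\ j,u\in[0,n],\ |j-u|\le1\}.
\end{equation}
Here we have used that the largest $|\xi_j|$, and the largest oscillation of $B$ over a unit interval, obey the same moment bound.

For $v\ge0$ let $\theta_v(t)$ be the first time at which the range of $B$ on $[v,\theta_v(t)]$ has length $2t$. Let $c_v(t)$ be the midpoint of this range, so that $c_0=c$.

\begin{lemma}\label{trop}
If $n\ge\theta_v(t)+2$, then $|\log R_{\lfloor v\rfloor+1}-c_v(t)|\le\Delta_n+\log n$.
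\end{lemma}

\begin{proof}
Write $k=\lfloor v\rfloor+1$. Let $u\in[v,\theta_v]$ be a time at which $B_u=c_v-t$, and choose the odd integer $m\in\{\lfloor u\rfloor+1,\lfloor u\rfloor+2\}$. Since $f_m\le1/\eta$, we have $R_m\le e^{t+V_{m-1}}\le e^{c_v+\Delta_n}$. For $k\le j<m$ we have $V_{j-1}\le c_v+t+\Delta_n$. Thus (\ref{ladder}) gives $R_k\le ne^{c_v+\Delta_n}$. The bound for $R_k^{-1}$ is obtained in the same way, from a time at which $B_u=c_v+t$ and an even $m$.
\end{proof}

\begin{prop}\label{couple}
Let $\kappa=(p-2)/(p+2)$ and $T\ge1$. With probability at least $1-CT^{-\kappa}$,
\begin{equation}\label{good}
\sup_{1\le t\le2T}|\varphi(t)-c(t)|\le CT^{1-\kappa}.
\end{equation}
Moreover $\E\int_T^{2T}|\varphi'-a|\,dt\le CT^{1-\kappa}$.
\end{prop}

\begin{proof}
Take $n=T^{2+\kappa}+2$. Since $\E\theta(2T)=CT^2$, the event $\theta(2T)+2>n$ has probability at most $CT^{-\kappa}$. By (\ref{KMT}) and the choice of $\kappa$, the same is true of the event $\Delta_n>T^{1-\kappa}$. Lemma \ref{trop} with $v=0$ gives (\ref{good}).

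Because $|\varphi'|\le1$, we have $|\varphi'-a|=a(c'-\varphi')$. When (\ref{good}) holds, the integral of this over each linear piece of $c$ is at most $CT^{1-\kappa}$. The mean number of pieces in $[T,2T]$ is $1+\log2$. When (\ref{good}) fails, the integral over $[T,2T]$ is at most $2T$.
\end{proof}

\section{From zeros to singular values}\label{s5}

Carry out the coupling independently on the two sides of the bond $b_0$. Say that a random variable is \emph{one-sided} if it is a function of the couplings and Brownian motion of a single side. Conditioning on that side and on $b_0$, and applying Lemma \ref{anti} to the other side, we get
\begin{equation}\label{avg}
\E\big[X e^{-|\Phi(t)|/4}\big]\le\frac Ct\,\E X\qquad(t\ge1,\ X\ge0\text{ one-sided}).
\end{equation}
This is how errors will be controlled on the rare event that $\Phi(t)$ is near zero.

For $t\ge1$ define the one-sided variables
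\[
e_\pm(t)=|\varphi_\pm'(t)-a_\pm(t)|^{1/2}+\int_{-\log t}^{\log t}|\varphi_\pm'(t+s)-a_\pm(t)|^{1/2}\,ds ,
\]
and set
\[
\mathcal E(t)=\begin{cases}2w(\Phi(t)),&t<1,\\ 4e^{-|\Phi(t)|/4}\big(e_+(t)+e_-(t)+t^{-1/2}\big),&t\ge1.\end{cases}
\]
We claim that
\begin{equation}\label{Eint}
\E\int_{\mathbb R}\mathcal E(t)\,dt<\infty .
\end{equation}
For $t<1$ this follows from $\Phi\le\xi_0+2t$ and $\E|\xi_0|<\infty$. For $t\ge1$, Lemma \ref{zig} gives $\PP(a_\pm(t+s)\ne a_\pm(t))\le2|s|/t$ when $|s|\le\log t$. Proposition \ref{couple} and Jensen's inequality then give
\[
\int_T^{2T}\E\,e_\pm(t)\,dt\le C(1+\log T)^2\,T^{1-\kappa/2}.
\]
Applying (\ref{avg}) and summing over dyadic $T$ proves (\ref{Eint}).

For a finite set $J$ of positive sites let $K_J=\one_J\Sigma\one_{\{m\le0\}}$. Write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The singular values of $K_J$ are at most $1$, so $\|K_J\|_2^2\le\|K_J\|_1$. The key point is that an upper bound for the larger quantity nearly matches a lower bound for the smaller one.

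\begin{prop}\label{sandwich}
With $\mathcal R_J=\int_{\mathbb R}\min\big(\mathcal E,\,2w(\Phi)\pi_J^{1/2}\big)\,dt$,
\[
\int_1^\infty2\bar a^2w(\Phi)\,\pi_J\,dt-\mathcal R_J\;\le\;\|K_J\|_2^2\;\le\;\|K_J\|_1\;\le\;\int_1^\infty2\bar a^2w(\Phi)\,\pi_J^{1/2}dt+\mathcal R_J .
\]
\end{prop}

\begin{proof}
By (\ref{Sig}),
\[
\|K_J\|_1\le\int_{\mathbb R}2w(\Phi)\big(\|\one_Jy_+\|\,\|y_-\|+\|\one_Jx_+\|\,\|x_-\|\big)\,dt .
\]
The bracket is always at most $\pi_J^{1/2}$. If $t\ge1$ and $\bar a(t)=0$, then $a_+=-a_-$, and (\ref{norms}) shows that the bracket is also at most $e_++e_-$. This proves the upper bound.

For the lower bound, (\ref{Sig}) gives $\|K_J\|_2^2=\int2w(\Phi(t))Q(t)\,dt$, where
\[
Q(t)=\int_{\mathbb R}2w(\Phi(\tilde t))\Big[\langle\one_Jy_+(t),y_+(\tilde t)\rangle\langle y_-(t),y_-(\tilde t)\rangle+\langle\one_Jx_+(t),x_+(\tilde t)\rangle\langle x_-(t),x_-(\tilde t)\rangle\Big]d\tilde t .
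\]
All four inner products are non-negative by Lemma \ref{xy}, so we may discard any part of the integral. Suppose that $t\ge1$ and $\bar a(t)=1$. Keep only the $y$ term, and only $\tilde t=t+s$ with $|s|\le\log t$. By (\ref{norms}),
\[
\|x_\pm(t)\|^2\le e_\pm,\qquad \|y_\pm(t+s)-y_\pm(t)\|\le2e_\pm,\qquad |\Phi(t+s)-\Phi(t)-2s|\le2(e_++e_-).
\]
Therefore the two inner products are at least $\pi_J-3e_+$ and $1-3e_-$ respectively, and
\[
w(\Phi(t+s))\ge(1-e_+-e_-)\,w(\Phi(t)+2s).
\]
The tail bound on $w$, together with $\min(1,z)\le\sqrt z$, gives
\[
1\ge\int_{-\log t}^{\log t}2w(\Phi(t)+2s)\,ds\ge1-2t^{-1/2}e^{|\Phi(t)|/4}.
\]
Multiplying the positive parts of these lower bounds,
\[
Q(t)\ge\pi_J-4e_+-4e_--2t^{-1/2}e^{|\Phi(t)|/4}.
\]
When $\bar a(t)=-1$ the same bound comes from the $x$ term. Thus $2w(\Phi)Q\ge\max(0,\,2\bar a^2w(\Phi)\pi_J-\mathcal E)$ for $t\ge1$, and the lower bound follows.
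\end{proof}

Next we compare these integrals with the number of zeros of $Z$. Let $t_1<t_2<\cdots$ be the kinks of $c_+$ and $c_-$ in $(1,\infty)$, and put
\[
\omega(t)=\int_{-\infty}^{\Phi(t)}w(u)\,du-\one\{Z(t)>0\} .
\]

\begin{prop}\label{count}
We have $\E\sum_i|\omega(t_i)|<\infty$. If $\chi:[1,\infty)\to\{0,1\}$ is constant between consecutive kinks, then for $T\ge1$, almost surely,
\[
\Big|\int_1^T2\bar a^2w(\Phi)\chi\,dt-\sum_{1\le t\le T:\,Z(t)=0}\chi(t)\Big|\le\chi(1)+\chi(T)+\int_1^\infty\chi\,\mathcal E\,dt+\sum_i|\omega(t_i)|\max_\pm\chi(t_i\pm0).
\]
\end{prop}

\begin{proof}
The sum over zeros equals $\int_1^T\bar a\chi\,d\one\{Z>0\}$. Since $|\Phi'-2\bar a|\le\sqrt2(e_++e_-)$, the integral on the left differs from $\int_1^T\bar a\chi\,w(\Phi)\Phi'\,dt$ by at most $\int\chi\mathcal E$. What remains is $\int_1^T\bar a\chi\,d\omega$. The function $\bar a\chi$ jumps only at the $t_i$, and by at most $1$, so integration by parts gives the inequality.

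Now consider the kinks in $[T,2T]$. By Proposition \ref{couple}, outside an event of probability $CT^{-\kappa}$ we have $|\Phi-Z|\le u:=C_1T^{1-\kappa}$ on this interval, for a suitable constant $C_1\ge1$. The number of kinks is Poisson with mean $2\log2$. By the Cauchy--Schwarz inequality, the exceptional event contributes at most $CT^{-\kappa/2}$ to the mean of $\sum|\omega(t_i)|$. Outside it, $|\omega(t_i)|\le e^{-u/2}$ unless $|Z(t_i)|\le2u$. Condition on the side to which the kink belongs. The other summand of $Z(t_i)$ is then uniform on $[-t_i,t_i]$, so $|Z(t_i)|\le2u$ has probability at most $2u/T$. Summing over dyadic $T$ completes the proof.
\end{proof}

\noindent{\it Proof of Theorem \ref{one}.}
Take $J=I$ in Proposition \ref{sandwich}, so that $\pi_J=1-\Pi_L$. The variable $\Pi_L$ is one-sided, so by (\ref{avg}) and Lemma \ref{loc},
\[
\E\int_1^{\sqrt L}w(\Phi)\,\Pi_L\,dt\le C,\qquad \E\int_{\sqrt L}^\infty w(\Phi)(1-\Pi_L)^{1/2}dt\le C .
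\]
By (\ref{Eint}), $\E\mathcal R_I\le C$. Proposition \ref{count} with $\chi=1$ now shows that both $\|K_I\|_2^2$ and $\|K_I\|_1$ differ from $N(\sqrt L)$ by a variable of bounded mean modulus.

Hypothesis (A) is invariant under translations and reflections. So the same statement holds for $\widetilde K=\one_I\Sigma\one_{\{m>L\}}$, with a counting function $\widetilde N$ attached to the bond $b_L$. The blocks $K_I$ and $\widetilde K$ occupy disjoint columns of $\one_I\Sigma\one_{I^c}$, whence
\[
\|K_I\|_2^2+\|\widetilde K\|_2^2=\sum_is_i^2\le\sum_is_i\le\|K_I\|_1+\|\widetilde K\|_1 .
\]
It follows that $\E\sum s_i(1-s_i)\le C$ and $\E|\sum s_i-N(\sqrt L)-\widetilde N(\sqrt L)|\le C$.

For $\frac12\le\alpha<\infty$, the function $g_\alpha$ in (\ref{S}) is $O(s)$ at $s=0$. It is smooth at $s=1$, being even in $\sqrt{1-s^2}$. Hence $|g_\alpha(s)-s\log2|\le Cs(1-s)$ on $[0,1]$, and
\begin{equation}\label{main}
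\E\Big|\mathcal S_\alpha(L)-\log2\,\big(N(\sqrt L)+\widetilde N(\sqrt L)\big)\Big|\le C .
\end{equation}
Proposition \ref{zeros} gives $\E N(\sqrt L)=\E\widetilde N(\sqrt L)=\frac16\log L$, and the theorem follows. \qed

\medskip
\noindent{\it Proof of Theorem \ref{two}.}
Use independent auxiliary randomness for the four Brownian motions underlying (\ref{main}). Let $2^m$ be the largest power of $2$ smaller than $L/2$. Up to time $2^m$ the four motions depend on disjoint sets of couplings, and so are independent.

Put $T=\sqrt L/\log L$. Then $\PP(\theta(T)>2^m)\le CT^2/L\to0$. With probability tending to one, $N(T)$ and $\widetilde N(T)$ therefore coincide with a pair of independent variables. Also $\E(N(\sqrt L)-N(T))=\frac13\log\log L=o(\sqrt{\log L})$. By Proposition \ref{zeros}, the sum $N(\sqrt L)+\widetilde N(\sqrt L)$ is asymptotically normal with centre $\frac13\log L$ and variance $\frac{14}{27}\log T\sim\frac7{27}\log L$. Now apply (\ref{main}). \qed

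\section{Spin correlations}\label{s6}

For Theorem \ref{three} we must locate the right-hand end of each singlet. Let $\ell(t)<\theta(t)$ be the time at which $B=B_+$ attains the extremum over $[0,\theta(t)]$ opposite to the one attained at $\theta(t)$. The function $\ell$ is positive, is constant between the kinks of $c_+$, and tends to infinity. The variable $\ell(t)/t^2$ has a law independent of $t$. This law has no atoms, since a fixed time is almost surely not a local extremum of $B$.

\begin{lemma}\label{where}
Fix $u,\rho>0$, and let $t=u\sqrt L$ and $n=\lfloor\rho L\rfloor$. Then $\Pi_n(t)-\one\{\ell(t)>\rho L\}\to0$ in probability as $L\to\infty$.
\end{lemma}

\begin{proof}
We have $\theta_v(t)\le\theta_{\rho L}(t)$ for $v\le\rho L$, and $\theta_{\rho L}(t)/L$ has a fixed law. Lemma \ref{trop} and (\ref{KMT}) therefore give
\begin{equation}\label{unif}
t^{-1}\sup_{v\le\rho L}\big(|\log R_{\lfloor v\rfloor+1}-c_v(t)|+|V_{\lfloor v\rfloor}-B_v|\big)\to0\quad\text{in probability.}
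\end{equation}
Introduce
\[
d_1=1-t^{-1}\sup_{v\le\rho L}|B_v-c(t)|,\qquad d_2=t^{-1}\sup_{v\le\rho L}|c_v(t)-c(t)| .
\]
By Brownian scaling, the joint law of $d_1$, $d_2$ and $\ell(t)/L$ does not depend on $L$.

Suppose that $\ell(t)>\rho L$. Then $c_v=c$ for $v\le\rho L$, and $d_1>0$ almost surely, since the two extrema are attained only at $\ell$ and $\theta$. By (\ref{R}) and (\ref{unif}), $\eta f_k\le\exp(-t(d_1-o(1)))$ uniformly for $k\le n$. Hence $1-\Pi_n\le\sum_{k\le n}\eta f_k\to0$.

Suppose that $\ell(t)<\rho L$, and take $v\le\rho L$ with $\ell<v<\theta$. On $[v,\theta]$ the range of $B$ is shorter than $2t$. Almost surely $B$ leaves $[c-t,c+t]$ immediately after time $\theta$, so $c_v\ne c$ and $d_2>0$. By (\ref{R}) and (\ref{unif}),
\[
-\log\Pi_n\ge\max_{k\le n+1}|\log R_k-\log R_1|\ge t(d_2-o(1)),
\]
so $\Pi_n\to0$. In both cases $o(1)$ denotes convergence to zero in probability.
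\end{proof}

\noindent{\it Proof of Theorem \ref{three}.}
By translation invariance,
\[
F(L):=\E\|K_{\{1,\dots,L\}}\|_2^2=\sum_{r\ge1}\min(r,L)\,G(r).
\]
Fix $\rho>1$, let $J=\{L+1,\dots,\lfloor\rho L\rfloor\}$, and put $\chi(t)=\one\{L<\ell(t)\le\rho L\}$. We will show that
\begin{equation}\label{incr}
F(\lfloor\rho L\rfloor)-F(L)=\E\|K_J\|_2^2\to\tfrac16\log\rho .
\end{equation}
For fixed $t$, both $\pi_J(t)$ and $\chi(t)$ tend to zero. So (\ref{Eint}) and dominated convergence give $\E\mathcal R_J\to0$. We claim that also
\begin{equation}\label{pichi}
\int_1^\infty\E|\pi_J(t)-\chi(t)|^{1/2}\,\frac{dt}t\to0 .
\end{equation}
Fix a large $T_0$ and a small $\delta$. The ranges $1\le t\le T_0$ and $\delta\le t/\sqrt L\le1/\delta$ contribute $o(1)$ by bounded convergence, the latter because of Lemma \ref{where} and $\pi_J=\Pi_L-\Pi_{\lfloor\rho L\rfloor}$. On the two remaining ranges bound the integrand by $\E\pi_J^{1/2}+\E\chi$. By Lemma \ref{loc} the first term contributes at most $C(\delta+T_0^{-2}+(\rho\delta^2)^{1/3})$. The second contributes at most the integral of $\PP(1<u^2\ell(1)\le\rho)\,du/u$ over $u\notin[\delta,1/\delta]$. This tends to zero with $\delta$, since the integral over all $u>0$ is $\frac12\log\rho$. Thus (\ref{pichi}) holds.

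Both $|\pi_J-\chi|$ and $|\pi_J^{1/2}-\chi|$ are at most $|\pi_J-\chi|^{1/2}$, which is one-sided. Proposition \ref{sandwich}, (\ref{avg}) and (\ref{pichi}) give
\[
\E\|K_J\|_2^2=\E\int_1^\infty2\bar a^2w(\Phi)\chi\,dt+o(1).
\]
Apply Proposition \ref{count} and let $T\to\infty$. By dominated convergence the mean of the error there tends to zero as $L\to\infty$. Hence
\[
\E\|K_J\|_2^2=\E\,\#\{t\ge1:\ Z(t)=0,\ L<\ell(t)\le\rho L\}+o(1).
\]
By scaling, the points $\log t$ with $Z(t)=0$, marked by $\ell(t)/t^2$, form a stationary marked point process. Its intensity is $\frac13$ by Proposition \ref{zeros}. For each value of the mark, the condition $L<\ell(t)\le\rho L$ confines $\log t$ to an interval of length $\frac12\log\rho$, and this interval moves to $+\infty$ with $L$. This proves (\ref{incr}).

Finally, $\tau(n):=F(n+1)-F(n)=\sum_{r>n}G(r)$ is non-increasing. Bounding each term of $\sum_{L\le n<\lfloor\rho L\rfloor}\tau(n)$ by its values at the ends, we deduce from (\ref{incr}) that
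\[
\frac{\log\rho}{6(\rho-1)}\le\liminf_{n\to\infty}n\tau(n)\le\limsup_{n\to\infty}n\tau(n)\le\frac{\rho\log\rho}{6(\rho-1)} .
\]
Now let $\rho\downarrow1$. \qed

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

Here we prove Proposition \ref{zeros}. Stationarity in $\log t$ follows from Brownian scaling. At a zero of $Z$ the two slopes are equal, and by Lemma \ref{zig} the later kinks are given by fresh Poisson processes of intensity $dt/t$. Scaling, and symmetry under a change of sign, show that the logarithms of the zeros form a renewal process. It remains to identify its renewal density.

Consider one copy of $c$, started at $t_0\ge0$ from $c(t_0)=0$ and $a(t_0)=1$. Thus $B$ starts from $t_0$, having already covered $[-t_0,t_0]$. The case $t_0=0$ is the unconditioned process. Let $t>t_0$ and $d=t-t_0$.

With probability $t_0/t$ there is no kink, and $(c(t),a(t))=(d,1)$. For $|u|<d$, the event $c(t)\ge u$ means that $B$ reaches $u+t$ before $u-t$, which has probability $(t+t_0-u)/2t$. So $c(t)$ has density $1/2t$ on $(-d,d)$. Having reached $u+t$, the motion falls by $2t$ before rising by a further $du$ with probability $du/2t$, to first order. This is the event $c(t)\in du$, $a(t)=-1$. The densities of $c(t)$ on the events $a(t)=\pm1$ are therefore
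\begin{equation}\label{dens}
p_\pm(u)=\frac{t\pm(u-t_0)}{4t^2},\qquad |u|<d .
\end{equation}

Now take two independent such copies. For an approximate identity $h_\epsilon$, the integral $\int|Z'|h_\epsilon(Z)\,dt$ over a compact subinterval of $(t_0,\infty)$ converges almost surely to the number of zeros there. It is bounded by one plus the number of kinks. The intensity of the zeros is thus twice the density of $Z(t)$ at $0$ on the event $a_+=a_-$. The atoms do not contribute, because $p_+(-d)=0$. By (\ref{dens}) the intensity is
\begin{equation}\label{inten}
2\int_{-d}^d\big(p_+(u)p_+(-u)+p_-(u)p_-(-u)\big)\,du
=\frac{\frac23d^3+2d(t+t_0)^2}{8t^4}=\frac1{3t}\Big(1-\frac{t_0^3}{t^3}\Big).
\end{equation}

With $t_0=0$ this gives $\E N(T)=\frac13\log T$. With $t_0>0$ it describes the zeros following a zero at $t_0$, since only the increments of $c_\pm$ matter. The renewal density in $s=\log(t/t_0)$ is then $\frac13(1-e^{-3s})$, whose Laplace transform is $1/(z^2+3z)$. The spacings consequently have Laplace transform $1/(1+3z+z^2)$, and so have mean $3$ and variance $7$.

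The first zero after $t=1$ exists almost surely, because (\ref{inten}) gives $\E N(T)\le\PP(N(T)\ge1)(1+\frac13\log T)$. The central limit theorem for renewal processes now applies, with variance $7/3^3$ per unit of $\log T$. \qed

\end{document}
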